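\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Differential operators on normal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\it Math classification:} 16S32, 14J17, 14F10}

\begin{abstract}
We prove that the ring of differential operators of a normal complex affine surface is Noetherian if and only if the tangent sheaf becomes free on a quasi-\'etale cover of each singular point. We also show that for cusp singularities this ring is finitely generated, although it is not Noetherian.
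\end{abstract}

\maketitle

\section{Introduction}

In the paper \cite{BGG} Bernstein, Gelfand and Gelfand answered some questions of Malgrange \cite{Mal} on the finiteness properties of differential operators on singular spaces. If $X$ is a complex affine variety, we denote by $D^k(X)$ the module of differential operators of order at most $k$ on its coordinate ring, and we set
$$D(X):=\bigcup_k D^k(X),\qquad \gr D(X):=\bigoplus_k D^k(X)/D^{k-1}(X).$$
When $X$ is smooth $\gr D(X)$ is the coordinate ring of the cotangent bundle, so that $D(X)$ is finitely generated and Noetherian. A single normal singular point can destroy both properties:

\begin{theorem}[Bernstein, Gelfand, Gelfand]
Let $X=\{x^3+y^3+z^3=0\}\subseteq\C^3$. Then $D(X)$ is neither Noetherian nor finitely generated.
\end{theorem}

This raises the problem of deciding for which varieties $D(X)$ is Noetherian. It is so for all curves, by Smith--Stafford \cite{SS} and Muhasky \cite{Muh}, and for quotient singularities, by Kantor \cite{Kan}. Two-dimensional cones were studied by Vigu\'e \cite{Vig}, and surfaces with a good $\C^*$-action by Levasseur \cite{Lev}. In these cases, as for the cubic cone, $D(X)$ is graded and can be examined one degree at a time. A general singularity has no such grading.

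In this paper we solve the problem for all normal surfaces. We say that the tangent sheaf $T_X$ is \emph{virtually free} at $x$ if the germ $(X,x)$ has a finite cover, unramified outside $x$, whose tangent sheaf is free (see Definition \ref{def:vf}).

\begin{theorem}\label{main}
Let $X$ be a normal complex affine surface. The following are equivalent:
\begin{enumerate}
\item $D(X)$ is left Noetherian;
\item $D(X)$ is right Noetherian;
\item $\gr D(X)$ is a finitely generated $\C$-algebra;
\item $T_X$ is virtually free at every singular point of $X$.
\end{enumerate}
\end{theorem}

Quotient singularities satisfy (4). They are the only ones that do precisely if every normal surface germ with free tangent sheaf is smooth. This is the Zariski--Lipman problem \cite{Lip}, which we do not address and on which Theorem \ref{main} does not depend. From its known cases we deduce, for instance, that a log canonical affine surface has a Noetherian ring of differential operators if and only if it has only quotient singularities (Corollary \ref{cor:lc}). See also Corollary \ref{cor:hyp} for hypersurfaces.

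Finite generation of $D(X)$ itself cannot be added to the list:

\begin{theorem}\label{main2}
Let $X$ be a singular normal affine surface all of whose singular points are cusps. Then $D(X)$ is generated, as a $\C$-algebra, by finitely many operators of order at most two, but it is neither left nor right Noetherian.
\end{theorem}

We do not determine all the surfaces for which $D(X)$ is finitely generated.

Our substitute for a grading is an extension of the tangent bundle to an orbifold resolution which is numerically flat on the exceptional divisor. We construct it by minimizing a discriminant under elementary modifications. This method goes back to Langton \cite{Lan} and was used by Chen and Sun \cite{CS} to extend reflexive sheaves across a blow-up; for Chern numbers of extensions on resolutions of surface singularities see Wahl \cite{Wahl}. As in \cite{BGG}, the ideals that fail to be finitely generated are found among the operators vanishing along the exceptional divisor.

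The paper is organized as follows. Section 2 collects what we need on orbifold resolutions and numerically flat bundles. In Section 3 we compute with differential operators in two special cases. Section 4 contains the proof of Theorem \ref{main}, and Section 5 its consequences, including Theorem \ref{main2}.

\section{Preliminaries}

\subsection{Notation and conventions}

The ground field is $\C$. A \emph{stack} is a separated Deligne--Mumford stack, and sheaves on it are taken in the \'etale topology. An \emph{orbifold} is a smooth stack of finite type with trivial generic stabilizer and quasi-projective coarse space. For proper stacks we freely use Serre duality, the theorem on formal functions and Grothendieck's existence theorem (see \cite{Ols} for the last one). Degrees and Chern numbers are rational numbers, and they can be computed on a finite flat cover by a smooth variety (see \cite{KV}).

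For a rank two bundle $V$ on a proper two-dimensional orbifold we put $\Delta(V):=4c_2(V)-c_1(V)^2$. This number is unchanged if we twist $V$ by a line bundle. If $H$ is an effective divisor, $Q$ is a line bundle on $H$ and $V'$ is the kernel of a surjection $V\to Q$, then
\begin{equation}\label{modif}
\Delta(V')=\Delta(V)-2\big(c_1(V)\cdot H-2\deg Q\big)-H^2 .
\end{equation}

\subsection{Differential operators}

Let $X=\Spec R$ be a normal surface. The $R$-module $D^k(X)$ is the dual of the module of principal parts of order $k$. Hence it is reflexive, and it consists of all the operators of order at most $k$ on the smooth locus $X_{\rm sm}$. Its formation commutes with localization and with the passage to analytic local rings. Moreover $D(\Spec R_f)$ is an Ore localization of $D(X)$, so that it is left (or right) Noetherian whenever $D(X)$ is.

\begin{definition}\label{def:vf}
The sheaf $T_X$ is \emph{virtually free} at $x\in X$ if there is a finite surjective map of normal analytic germs $(X',x')\to(X,x)$, unramified outside $x'$, such that $T_{X',x'}$ is free.
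\end{definition}

\begin{remark}\label{formal}
The punctured analytic germ at $x$ and the punctured spectrum of $\widehat\cO_{X,x}$ have the same finite \'etale covers, and freeness of a finite module can be tested after completion. Thus $T_X$ is virtually free at $x$ as soon as it becomes trivial on a finite \'etale cover of the punctured spectrum of $\widehat\cO_{X,x}$.
\end{remark}

\subsection{Orbifold resolutions}\label{ss:orb}

For the rest of this section $X$ is a normal quasi-projective surface with exactly one singular point $x$, and we assume that $x$ is not a quotient singularity.

\begin{lemma}\label{model}
There are an orbifold $Y_1$ and a proper morphism $Y_1\to X$, which is an isomorphism over $X\setminus\{x\}$, such that:
\begin{enumerate}
\item the reduced fibre $E=\sum_{i=1}^r E_i$ over $x$ is a connected normal crossing divisor, whose components are smooth and meet at points with trivial stabilizer;
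\item $(K_{Y_1}+E)\cdot E_i\geq0$ for every $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a log resolution with its reduced exceptional divisor, and run the minimal model program of this pair over $X$. We obtain a dlt pair $(Y_0,E_0)$ with $K_{Y_0}+E_0$ nef over $X$, where $E_0$ is the reduced exceptional divisor. If $E_0=0$, then $X=Y_0$ is klt and $x$ is a quotient singularity. Hence $E_0$ is the whole reduced fibre.

Where $(Y_0,E_0)$ does not have simple normal crossings, it is analytically the quotient of $(\C^2,\text{a coordinate axis})$ by a cyclic group acting freely outside the origin (see \cite[\S\S 3.7, 4.1]{KM} for these facts). We let $Y_1$ be the canonical orbifold of $Y_0$ (see \cite[Proposition 2.8]{Vis}).
\end{proof}

For $N\geq1$ let $Y_N\to Y_1$ be the orbifold obtained by extracting an $N$-th root of every $E_i$ (see \cite{Cad}). The pull-back of $E_i$ is $NF_i$, with $F_i$ smooth, and $F:=\sum F_i$ has normal crossings. The generic stabilizer of $F_i$ is $\mu_N$ and the matrix $(F_i\cdot F_j)$ is negative definite. Since $K_{Y_N}+F$ is the pull-back of $K_{Y_1}+E$, we have
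\begin{equation}\label{nef}
(K_{Y_N}+F)\cdot F_i\geq 0\quad\text{for every } i.
\end{equation}

\subsection{Numerically flat bundles}

Fix $N$ and set $Y:=Y_N$.

\begin{definition}(cf.\ \cite{DPS}).
A vector bundle on $F$, or on $Y$, is \emph{numerically flat} if its pull-back to every smooth projective curve mapping to $F$ is semistable of degree zero.
\end{definition}

Duals, extensions, tensor products and symmetric powers of numerically flat bundles are numerically flat. A morphism between semistable bundles of degree zero on a smooth curve has constant rank. As $F$ is connected, a morphism between numerically flat bundles on $F$ has constant rank too. In particular a non-zero section of such a bundle on $F$ vanishes nowhere.

If a rank two bundle on $F_i$ becomes unstable on some curve, then the destabilizing subbundle descends to $F_i$, by its uniqueness.

\begin{lemma}\label{nopoles}
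Let $V$ be a vector bundle on $Y$ such that $H^0(F_i,V\otimes L)=0$ for every $i$ and every line bundle $L$ of negative degree on $F_i$. Then $H^0(Y,V(*F)/V)=0$. In particular every section of $V$ on $Y\setminus F$ extends to $Y$. This applies when $V$ is numerically flat.
\end{lemma}

\begin{proof}
Let $Z>0$ be a divisor supported on $F$. Since $Z^2<0$, it has a component $F_i$ with $Z\cdot F_i<0$. The sequence
$$0\to V(Z-F_i)/V\to V(Z)/V\to V(Z)|_{F_i}\to0$$
then gives $H^0(V(Z)/V)=0$, by induction on $Z$.
\end{proof}

The point of the next lemma is that the condition on $L$ does not depend on $V$.

\begin{lemma}\label{vanishing}
Assume that $X$ is affine, and let $L$ be a line bundle on $Y$ with $L\cdot F_i\geq K_Y\cdot F_i$ for every $i$. Then $H^1(Y,V\otimes L)=0$ for every numerically flat bundle $V$ on $Y$.
\end{lemma}

\begin{proof}
By the theorem on formal functions it suffices to show that $H^1(Z,V\otimes L)=0$ for all $Z>0$ supported on $F$. Choose $F_i\leq Z$ with $Z\cdot F_i<0$. The kernel of the restriction from $Z$ to $Z-F_i$ is $V\otimes L(F_i-Z)|_{F_i}$. Its $H^1$ is dual to $H^0\big(F_i,V^\vee\otimes L^{-1}(K_Y+Z)\big)$, which vanishes because $(K_Y-L+Z)\cdot F_i<0$. We conclude by induction on $Z$.
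\end{proof}

\section{Some special cases}

In this section we treat two situations in which the operators can be written down on a cover of the punctured germ. The first is a direct extension of the well-known argument for quotient singularities (cf.\ \cite{Kan}).

\begin{proposition}\label{easy}
Let $X=\Spec R$ be a normal surface such that $T_X$ is virtually free at every singular point. Then $\gr D(X)$ is finitely generated.
\end{proposition}

\begin{proof}
Let $x$ be a singular point and let $\cO\subseteq\cO'$ be the analytic local rings of a cover as in Definition \ref{def:vf}. Passing to the Galois closure, we can assume that $\cO=(\cO')^\Gamma$ for a finite group $\Gamma$. By reflexivity $D^k(\cO)=D^k(\cO')^\Gamma$. If $\xi_1,\xi_2$ is a basis of the vector fields of $\cO'$, then, again by reflexivity, the operators $\xi_1^a\xi_2^b$ with $a+b\leq k$ form a basis of $D^k(\cO')$. Since taking invariants is exact,
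$$\gr D(X)\otimes_R\cO=\cO'[\xi_1,\xi_2]^\Gamma,$$
which is a finitely generated $\cO$-algebra. By faithful flatness $\gr D(X)$ is generated in bounded degree at each of the finitely many singular points. At the other points it is generated in degree one, and each graded piece is a finite $R$-module.
\end{proof}

We now recall the description of a cusp (see \cite[\S2]{Hir}). A basis of punctured neighbourhoods is given by the quotients of
$$W_c:=\{(z_1,z_2)\in\C^2\mid \operatorname{Im}z_1>0,\ \operatorname{Im}z_1\operatorname{Im}z_2>c\},\qquad c>0,$$
by a group $M^\vee\rtimes U$ acting freely. Here $M^\vee\subseteq\mathbb R^2$ is a lattice in a real quadratic field, acting by translations, and $U$ is generated by $(z_1,z_2)\mapsto(uz_1,u^{-1}z_2)$, for a totally positive unit $u\neq1$. On the non-zero elements $m=(m_1,m_2)$ of the dual lattice $M$, the quantity $|m_1m_2|$ is bounded away from zero.

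\begin{proposition}\label{cusp}
Let $X=\Spec R$ be a normal surface whose singular points are cusps. Then $D(X)$ is generated by finitely many operators of order at most two.
\end{proposition}

\begin{proof}
Let $\cO$ be the analytic local ring of a cusp. Then $D(\cO)$ is the ring of the invariant holomorphic operators defined on some $W_c$. Put
$$\theta_j:=\frac1{2\pi\sqrt{-1}}\frac{\partial}{\partial z_j},\qquad e_m:=\exp\big(2\pi\sqrt{-1}(m_1z_1+m_2z_2)\big),\qquad\Box:=\theta_1\theta_2 .$$
The operator $\Box$ is invariant. We claim that, together with $D^1(\cO)$, it generates $D(\cO)$.

As $U$ acts diagonally, it is enough to consider an invariant operator $g\,\theta_1^i\theta_2^j$. The constant Fourier coefficient of $g$ is zero unless $i=j$. After subtracting a multiple of $\Box^i$, our operator is therefore
$$P=\sum_{m\neq0}f_m\,e_m\,s^it^j,\qquad s:=\theta_1/m_1,\quad t:=\theta_2/m_2,$$
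where $f_m\in\C$ depends only on the $U$-orbit of $m$. For every polynomial $h$ we have
$$\Box\cdot e_mh(s,t)=m_1m_2\,e_m(s+1)(t+1)h(s,t),\qquad e_mh(s,t)\cdot\Box=m_1m_2\,e_m\,st\,h(s,t).$$
The polynomials $st$ and $(s+1)(t+1)$ generate the ring of symmetric polynomials, over which $\C[s,t]$ has basis $1,s$. Hence there is a finite expression
$$s^it^j=\sum_{a,b\geq0,\ \varepsilon\in\{0,1\}}c_{ab\varepsilon}\big((s+1)(t+1)\big)^as^\varepsilon(st)^b,\qquad c_{ab\varepsilon}\in\C.$$
It follows that $P=\sum c_{ab\varepsilon}\,\Box^aP_{ab\varepsilon}\Box^b$, where
$$P_{ab\varepsilon}:=\sum_{m\neq0}f_m(m_1m_2)^{-a-b}e_m\,s^\varepsilon .$$
This series converges on $W_c$, because its Fourier coefficients differ from those of $g$ by a Laurent monomial in $m_1,m_2$, which has polynomial growth on $M\setminus\{0\}$. It is invariant, so that $P_{ab\varepsilon}\in D^1(\cO)$ and the claim follows.

The products of $l$ elements of $D^2(X)$ span an $R$-submodule $G_l\subseteq D^{2l}(X)$. Since $D^2(\cO)=\cO\cdot D^2(X)$ is stable under right multiplication by $\cO$, the module $\cO\cdot G_l$ contains all the products of $l$ elements of $D^2(\cO)$. By the claim and faithful flatness, for fixed $k$ and $l\gg0$ we have $D^k(X)\subseteq G_l$ at the singular points. The same clearly holds at the smooth ones. Thus $D(X)$ is generated by a finite set of algebra generators of $R$ and a finite set of module generators of $D^2(X)$.
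\end{proof}

\section{Main results}

In this section we prove Theorem \ref{main}. Until its final proof, $X$ is a normal affine surface with exactly one singular point $x$, which is not a quotient singularity, and we keep the notation of \S\ref{ss:orb}.

We first extend the tangent bundle of $X\setminus\{x\}$ to a numerically flat bundle $\Lambda$ on some $Y_N$ (Proposition \ref{flat}). Every operator on $X$ turns out to be locally a polynomial in sections of $\Lambda$, so that it can be restricted to $F$ (Proposition \ref{algebroid}). If $D(X)$ is Noetherian, these restrictions have two algebraically independent symbols (Proposition \ref{trdeg}). This forces $\Lambda$ to be trivial on a finite cover, first along $F$ (Lemma \ref{cover}) and then to all orders (Theorem \ref{lifting}).

\begin{proposition}\label{flat}
For some $N$ there is a numerically flat bundle $\Lambda$ on $Y_N$ whose restriction to $Y_N\setminus F=X\setminus\{x\}$ is the tangent bundle.
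\end{proposition}

\begin{proof}
In this proof we replace $X$ by a projective compactification which is smooth outside $x$. By an \emph{extension} we mean a vector bundle on some $Y_N$ extending $T_{X\setminus\{x\}}$. Reflexive sheaves on $Y_N$ are locally free, so that giving an extension amounts to giving a lattice at the generic point of each $F_i$. Pulling back from $Y_N$ to $Y_{NN'}$ does not change $\Delta$.

\smallskip
\emph{Step 1: $\Delta$ is bounded below on the set of all extensions.} Fix a line in the generic fibre of $T_X$. For every extension $W$ it determines an exact sequence $0\to L\to W\to L'\otimes\mathcal I_\Sigma\to0$, with $L,L'$ line bundles and $\Sigma$ zero-dimensional. Then
$$\Delta(W)=-(c_1(L)-c_1(L'))^2+4\deg\Sigma .$$
The class $c_1(L)-c_1(L')$ is the pull-back of $G+Z$, where $G$ is a fixed class on $Y_1$ and $Z$ is a $\Q$-divisor supported on $E$. By negative definiteness $(G+Z)^2$ is bounded above. The same formula shows that the numbers $\Delta(V)$, for $V$ an extension on $Y_1$, have a common denominator.

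\smallskip
\emph{Step 2: parametrization of the extensions.} Let $V$ be an extension on $Y_1$ and choose line subbundles $S_i\subseteq V|_{E_i}$, with quotients $Q_i$. Given $\alpha\in([0,1]\cap\Q)^r$, take $N$ with $N\alpha\in\Z^r$ and put $H_i:=N\alpha_iF_i$. Omitting pull-backs to $Y_N$, we define
$$V(\alpha):=\ker\Big(V\to\bigoplus_iQ_i|_{H_i}\Big).$$

Up to a twist by a divisor supported on $F$, every extension is of this form. Indeed, let $t$ be a uniformizer of $E_i$ and let $s^N=t$. At the generic point of $F_i$ an extension is a $\mu_N$-stable lattice. Hence it has a basis $s^be,s^{b'}e'$, where $e,e'$ are rational vector fields on $X$. After twisting, and multiplying $e'$ by a power of $t$, we have $b=0$ and $0\leq b'<N$. We then take for $V$ the extension with basis $e,e'$ at $E_i$, for $S_i$ the subbundle generically spanned by $e$, and $\alpha_i:=b'/N$.

Set $g_i:=\deg S_i-\deg Q_i$. For $i\neq j$ let $n^+_{ij}$ (resp.\ $n^-_{ij}$) be the number of points of $E_i\cap E_j$ at which the fibres of $S_i$ and $S_j$ are equal (resp.\ distinct). We claim that
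\begin{equation}\label{quadratic}
\Delta(V(\alpha))=\Delta(V)-2\sum_ig_i\alpha_i-\sum_iE_i^2\,\alpha_i^2-2\sum_{i<j}(n^+_{ij}-n^-_{ij})\alpha_i\alpha_j .
\end{equation}
To see this, perform the modifications one at a time, setting $V_0:=V$ and $V_j:=\ker(V_{j-1}\to Q_j|_{H_j})$. Consider a point of $E_i\cap E_j$ with $i<j$.
\begin{itemize}
\item If the two fibres are equal, $V$ has a local basis $e,e'$ such that $e$ spans both $S_i$ and $S_j$. Then $V_{j-1}=\cO e\oplus\cO(-H_i)e'$, and its image in $Q_j|_{H_j}$ is $Q_j(-H_i)|_{H_j}$.
\item If they are distinct, $V$ has a local basis $e,e'$ such that $e$ spans $S_i$ and $e'$ spans $S_j$. Then $e\in V_{j-1}$ generates $Q_j|_{H_j}$.
\end{itemize}
So the image of $V_{j-1}$ is a line bundle on $H_j$ of degree $\alpha_j\big(\deg Q_j-\sum_{i<j}n^+_{ij}\alpha_i\big)$. Moreover
$$c_1(V_{j-1})\cdot H_j=\alpha_j\Big(\deg S_j+\deg Q_j-\sum_{i<j}(n^+_{ij}+n^-_{ij})\alpha_i\Big).$$
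Now \eqref{quadratic} follows from \eqref{modif}.

\smallskip
\emph{Step 3: $\Delta$ attains its infimum.} The quadratic part of \eqref{quadratic} is at least $-(\sum|\alpha_i|E_i)^2$, so that it is positive definite. It belongs to a finite set of forms, and all the coefficients of \eqref{quadratic} have a common denominator independent of $V$ and of the $S_i$.

The minimum of \eqref{quadratic} on the real cube $[0,1]^r$ is attained at the unique critical point of its restriction to some face. By Cramer's rule this point is rational, with a denominator independent of $V$ and of the $S_i$. Hence these minima are values of $\Delta$ on extensions, and they have a common denominator. By Step 1 there is a smallest one, say $\Delta(W)$, with $W$ an extension on $Y_N$. By Step 2 it is the minimum over all extensions.

\smallskip
\emph{Step 4: conclusion.} Suppose that $W|_{F_i}$ has a line subbundle $S$, with quotient $Q$, such that $g:=\deg S-\deg Q>0$. Pull back to $Y_{NN'}$, and take the kernel of the map from $W$ to the restriction of $Q$ to the reduced preimage of $F_i$. By \eqref{modif} this changes $\Delta$ by $-2g/N'-F_i^2/(N')^2$, which is negative for $N'\gg0$. This contradicts the choice of $W$, so that every $W|_{F_i}$ is semistable.

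Finally choose a $\Q$-divisor $Z$ supported on $F$ with $2Z\cdot F_i=-\deg W|_{F_i}$ for all $i$. After replacing $N$ by a multiple $Z$ is integral, and $\Lambda:=W(Z)$ is numerically flat.
\end{proof}

From now on we fix $Y:=Y_N$ and $\Lambda$ as in Proposition \ref{flat}.

\begin{proposition}\label{algebroid}
We have $\Lambda\subseteq T_Y(-\log F)$ and $[\Lambda,\Lambda]\subseteq\Lambda$. Let $\cD$ be the sheaf of rings of differential operators on $Y$ generated by $\cO_Y$ and $\Lambda$, and let $\cD^k\subseteq\cD$ consist of the operators of order at most $k$. Then
$$\cD^k/\cD^{k-1}=\Sym^k\Lambda\qquad\text{and}\qquad D^k(X)=H^0(Y,\cD^k).$$
\end{proposition}

\begin{proof}
The bundle $T_Y(-\log F)|_{F_i}$ has a trivial line subbundle, whose quotient has degree $-(K_Y+F)\cdot F_i$. By \eqref{nef} this degree is not positive, so that Lemma \ref{nopoles} applies to $\Lambda^\vee\otimes T_Y(-\log F)$. The identity on $Y\setminus F$ therefore extends to an inclusion $\Lambda\subseteq T_Y(-\log F)$.

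Since $[\xi,f\eta]=f[\xi,\eta]+\xi(f)\eta$, the bracket induces an $\cO_Y$-linear map $\bigwedge^2\Lambda\to\Lambda(*F)/\Lambda$. This map is zero, by Lemma \ref{nopoles} applied to $\Lambda\otimes\det\Lambda^{\vee}$.

It follows that, if $\xi_1,\xi_2$ is a local basis of $\Lambda$, the monomials $\xi_1^a\xi_2^b$ span $\cD$ as a left $\cO_Y$-module. Their symbols are linearly independent, whence the first equality. In particular the left $\cO_Y$-module $\cD^k$ is a numerically flat bundle. On $Y\setminus F$ it is the sheaf of all the operators of order at most $k$, and Lemma \ref{nopoles} gives the second equality.
\end{proof}

Let $Z\geq0$ be supported on $F$. As the sections of $\Lambda$ are logarithmic, $\cD(-Z):=\cO_Y(-Z)\cD=\cD\,\cO_Y(-Z)$ is a two-sided ideal of $\cD$. In particular $\cD|_F=\cD/\cD(-F)$ is a sheaf of rings. We set
$$B:=\operatorname{Im}\big(D(X)\to H^0(F,\cD|_F)\big),\qquad B_k:=B\cap H^0(F,\cD^k|_F).$$
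Note that an element of $B_k$ need not come from an operator of order $k$ on $X$. Taking symbols on $F$ we obtain a graded subalgebra
$$A:=\bigoplus_kB_k/B_{k-1}\subseteq\bigoplus_kH^0(F,\Sym^k\Lambda).$$
Non-zero sections of $\Sym^k\Lambda|_F$ vanish nowhere. Hence evaluation at any point $p\in F$ embeds $A$ into the polynomial ring $\Sym\Lambda_p$, and $\dim B_k\leq\binom{k+2}2$.

\begin{proposition}\label{trdeg}
If $D(X)$ is left or right Noetherian, then $A$ has transcendence degree two over $\C$.
\end{proposition}

\begin{proof}
Let $p\cong B\mu_N$ be a general point of $F_1$, seen as a divisor on $F_1$. Choose $Z>0$ supported on $F$, with coefficients divisible by $N$, such that all the numbers $-Z\cdot F_i$ are large. By Lemma \ref{vanishing} and Serre duality on $F_1$, we can arrange that for every numerically flat $V$
$$H^1(Y,V(-Z))=H^1(Y,V(-Z-F_1))=H^1\big(F_1,V(-Z)|_{F_1}(-p)\big)=0.$$
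Then, for every $k$, all the maps
\begin{multline*}
H^0(Y,\cD^k(-Z))\to H^0\big(Y,(\Sym^k\Lambda)(-Z)\big)\\
\to H^0\big(F_1,(\Sym^k\Lambda)(-Z)\big)\to(\Sym^k\Lambda_p)^{\mu_N}
\end{multline*}
are surjective. Here we have fixed a trivialization of $\cO_Y(-Z)|_p$.

Consider the two-sided ideal $I:=H^0(Y,\cD(-Z))$ of $D(X)$, and let $\bar I$ be its image in the sections of $\cD(-Z)/\cD(-Z-F_1)$. Both actions of $D(X)$ on $\bar I$ factor through $B$. We treat the left Noetherian case, the other being symmetric. Then $\bar I$ is a quotient of the left module $B^{\oplus q}$, for some $q$.

Suppose that $A$ has transcendence degree at most one. Then there is a homogeneous element $\tau\in(\Sym\Lambda_p)^{\mu_N}$, say of degree $d$, which is transcendental over $A$. For $0\leq j\leq q$ choose an element of $H^0(Y,\cD^{jd}(-Z))$ mapping to $\tau^j$, and call $u_j$ its image in $\bar I$. The $u_j$ are linearly independent over $B$. Indeed the part of highest order of a non-trivial relation $\sum b_ju_j=0$, evaluated at $p$, would be a non-trivial polynomial equation for $\tau$ over $A$.

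Thus $B^{\oplus(q+1)}$ embeds into $\bar I$, and this embedding lifts to an injective $B$-linear map $B^{\oplus(q+1)}\to B^{\oplus q}$. If the entries of its matrix lie in $B_e$, we get
$$(q+1)\dim B_k\leq q\dim B_{k+e}\qquad\text{for all }k .$$
This is impossible, because $\dim B_k$ is positive and has polynomial growth.
\end{proof}

\begin{lemma}\label{cover}
If $A$ has transcendence degree two, then $\Lambda|_F$ becomes trivial on a connected finite \'etale cover $F'\to F$.
\end{lemma}

\begin{proof}
Some graded piece of $A$ contains a pencil. The product of three distinct members of the pencil is a section $\sigma\in H^0(F,\Sym^k\Lambda)$ having, at any given point, at least three distinct linear factors.

Multiplication by the partial derivatives of $\sigma$ defines a map of numerically flat bundles $\Lambda^\vee\otimes\Sym^{k-1}\Lambda\to\Sym^{2k-2}\Lambda$ on $F$. At a point where $\sigma$ has $s$ distinct factors, the greatest common divisor of the two derivatives has degree $k-s$, and the image consists of all its multiples. So the corank is $k-s$, and $s$ is constant on $F$. As factors can only merge under specialization, their multiplicities $m_1,\dots,m_s$ are constant as well.

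Binary forms with prescribed multiplicities form a smooth variety, over which the orderings of the factors give a finite \'etale cover. Since $F$ is reduced, on a finite \'etale cover of $F$ the factors of $\sigma$ define line subbundles $L_1,\dots,L_s\subseteq\Lambda$, any two of which are complementary. As $s\geq3$, they are all isomorphic to one line bundle $L$, and $\Lambda\cong L^{\oplus2}$. Finally $\sigma$ trivializes $\bigotimes L_i^{m_i}\cong L^k$, so that $L$ becomes trivial on a further $\mu_k$-cover.
\end{proof}

We pair $\C[\xi_1,\xi_2]$ with $\C[[y_1,y_2]]$ by the rule $\langle\xi^\alpha,y^\beta\rangle=\alpha!\,\delta_{\alpha\beta}$.

\begin{lemma}\label{fields}
Let $A\subseteq\C[\xi_1,\xi_2]$ be a graded subalgebra of transcendence degree two, and let $v=v_1\partial_{y_1}+v_2\partial_{y_2}$, with $v_1,v_2$ forms of degree $l\geq1$. Suppose that $\langle\sigma,v(f)\rangle=0$ for every $k$, every $\sigma\in A$ of degree $k$ and every form $f$ of degree $k-l+1$. Then $v=0$.
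\end{lemma}

\begin{proof}
The hypothesis says that the transpose $\xi_1v_1(\partial_\xi)+\xi_2v_2(\partial_\xi)$ of $v$ annihilates $A$. At a general point of $\C^2$ two elements of $A$ are local coordinates, so that every jet at that point is the jet of an element of $A$. Hence the transpose is the zero operator, and $v=0$.
\end{proof}

\begin{theorem}\label{lifting}
If $A$ has transcendence degree two, then $T_X$ is virtually free at $x$.
\end{theorem}

\begin{proof}
The cover $F'\to F$ of Lemma \ref{cover} extends uniquely to every thickening of $F$. By Grothendieck's existence theorem it comes from a finite \'etale cover $Y'$ of $Y\times_X\Spec\widehat\cO_{X,x}$. By Remark \ref{formal} it is enough to prove that $\Lambda$ is trivial on $Y'$. Fix a basis of $\Lambda|_{F'}$. Since $H^0(F',\cO)=\C$, it identifies $A$ with a graded subalgebra of $\C[\xi_1,\xi_2]$.

We shall use the sheaf of jets
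$$\cJ:=\varprojlim_k\mathcal Hom_{\cO}(\cD^k,\cO),$$
where $\cD^k$ is a left $\cO$-module. It is a commutative $\cO$-algebra, with product dual to the Leibniz rule. The Leibniz rule for ordered monomials in a local basis of $\Lambda$ is the binomial formula, so that $\cJ$ is locally a power series ring in two variables over $\cO$. Let $\cJ_+$ be the annihilator of $\cD^0$. Then $\cJ=\cO\oplus\cJ_+$, the annihilator of $\cD^k$ is $\cJ_+^{k+1}$, and the induced pairing of $\Sym^k\Lambda$ with $\cJ_+^k/\cJ_+^{k+1}=\Sym^k\Lambda^\vee$ is the one defined before Lemma \ref{fields}.

We pull back each $\cD^k$ to $Y'$ and to the thickenings $nF'$, and we keep the notation $\cJ$ for the limit of the duals. Obstructions to lifting sections will be computed, coefficient by coefficient, as \v Cech classes for an affine \'etale cover. We prove by induction on $n\geq1$ the following statement:
\begin{itemize}
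\item[$(*)_n$] there are $y_1,y_2\in H^0(nF',\cJ_+)$ whose images in $\Lambda^\vee|_{F'}$ form the basis dual to the chosen one.
\end{itemize}

\smallskip
\emph{The case $n=1$.} We work on $F'$. Suppose that $y_1,y_2$ have been constructed modulo $\cJ_+^l$, with $l\geq2$. Choose local liftings modulo $\cJ_+^{l+1}$. Their differences define classes $c_1,c_2\in H^1(F',\cO)\otimes\C[y]_l$, where $\C[y]_l$ is the space of forms of degree $l$, and we must show that these classes vanish.

Let $b\in B_k$ have symbol $\sigma$, and let $f$ be a form of degree $k-l+1\geq1$. Substituting the local liftings in $f$ gives local sections of $\cJ/\cJ_+^{k+1}$. Their differences lie in $\cJ_+^k/\cJ_+^{k+1}$ and represent $\sum c_i\,\partial_{y_i}f$. Pairing these local sections with $b$ we obtain local functions whose differences represent $\langle\sigma,\sum c_i\,\partial_{y_i}f\rangle$. Hence this class is zero in $H^1(F',\cO)$.

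For every linear form $\varphi$ on $H^1(F',\cO)$, Lemma \ref{fields} now gives $\sum\varphi(c_i)\partial_{y_i}=0$. So $c_1=c_2=0$ and $y_1,y_2$ lift modulo $\cJ_+^{l+1}$. Passing to the limit over $l$ we get $(*)_1$.

\smallskip
\emph{The inductive step.} Assume $(*)_n$, and denote restriction to $F'$ by a bar. We have $\cJ|_{F'}=\cO_{F'}[[\bar y_1,\bar y_2]]$. With $\cN:=\cO(-nF')|_{F'}$ there is an exact sequence
$$0\to\cN[[\bar y]]\to\cJ|_{(n+1)F'}\to\cJ|_{nF'}\to0,$$
whose connecting map
$$\delta\colon H^0(nF',\cJ)\to H^1(F',\cN)\otimes\C[[\bar y]]$$
satisfies $\delta(uw)=\bar u\,\delta(w)+\bar w\,\delta(u)$. Put $K:=\delta\big(H^0(nF',\cO)\big)\subseteq H^1(F',\cN)$.

An operator $P\in D(X)$ defines an $\cO$-linear map $\cJ\to\cO$ on the whole of $Y'$. Therefore
$$\langle\bar P,\delta(u)\rangle=\delta\langle P,u\rangle\in K\qquad\text{for all }u\in H^0(nF',\cJ).$$
Let $\varphi$ be a linear form on $H^1(F',\cN)$ vanishing on $K$, and consider the formal vector field $v:=\sum\varphi(\delta y_i)\,\partial_{\bar y_i}$. It has no constant term, because $y_i\in\cJ_+$. Taking $u=f(y_1,y_2)$ above, we find that
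$$\langle b,v(f)\rangle=0\qquad\text{for all } b\in B\text{ and all polynomials }f .$$

Suppose that $v\neq0$, and let $v'$ be its lowest homogeneous part, with coefficients of degree $l$. If $b\in B_k$ has symbol $\sigma$ and $f$ is a form of degree $k-l+1$, then $\langle\sigma,v'(f)\rangle=\langle b,v(f)\rangle=0$. This contradicts Lemma \ref{fields}. Hence $v=0$ for every such $\varphi$, that is, $\delta y_i\in K\otimes\C[[\bar y]]$.

Since $\delta$ kills the constants, we can write finite sums
$$\delta y_i=\sum_j\delta(a_j)\,f_{ij}(\bar y),$$
where $a_j\in H^0(nF',\cO)$ satisfies $\bar a_j=0$, and the $f_{ij}$ are power series without constant term. The sections $y_i-\sum_ja_jf_{ij}(y)$ of $\cJ_+$ restrict to $\bar y_i$ on $F'$ and are killed by $\delta$. Thus they lift to $(n+1)F'$, and $(*)_{n+1}$ holds.

\smallskip
In particular our basis of $\Lambda^\vee|_{F'}$ lifts to $H^0(nF',\Lambda^\vee)$ for every $n$. These spaces are finite-dimensional, so that it lifts to their inverse limit, which is $H^0(Y',\Lambda^\vee)$. The lifted sections form a basis along $F'$. As $Y'$ is proper over a local ring, they form a basis everywhere.
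\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{easy} shows that (4) implies (3). Moreover (3) implies (1) and (2), since a positively filtered ring with Noetherian associated graded ring is Noetherian.

Assume (1) or (2), and let $x$ be a singular point. Passing to a principal open subset we can suppose that it is the only one. If $x$ is a quotient singularity, then it has a smooth cover as in Definition \ref{def:vf}. Otherwise $T_X$ is virtually free at $x$ by Proposition \ref{trdeg} and Theorem \ref{lifting}.
\end{proof}

\section{Quotient singularities}

\subsection{Characterization of quotient singularities}

A normal germ with free tangent sheaf is known to be smooth if it is log canonical (Druel \cite{Dru}, Graf--Kov\'acs \cite{GK}), if it is quasi-homogeneous (Hochster \cite{Hoc}) or if it is a hypersurface (Scheja--Storch \cite{SSt}). The first two results give the following statement. For its quasi-homogeneous part compare \cite{Vig} and \cite{Lev}.

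\begin{corollary}\label{cor:lc}
Let $X$ be a normal affine surface each of whose singular points is log canonical or quasi-homogeneous. Then $D(X)$ is left (or right) Noetherian if and only if $X$ has only quotient singularities.
\end{corollary}

\begin{proof}
Both classes of germs are stable under finite covers unramified outside the singular point. If $T_X$ is virtually free at $x$, then a Galois cover as in Definition \ref{def:vf} is smooth by the results just recalled, so that $x$ is a quotient singularity. The converse is clear, and we conclude by Theorem \ref{main}.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Theorem \ref{main2}]
A cusp is log canonical and is not a quotient singularity. It suffices to combine Proposition \ref{cusp} and Corollary \ref{cor:lc}.
\end{proof}

A cover of a hypersurface need not be a hypersurface, but the topology of the link can make the cover unnecessary:

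\begin{corollary}\label{cor:hyp}
Let $X$ be a normal affine surface and let $x\in X$ be a singular point of embedding dimension three. Suppose that the fundamental group of the link of $x$ has no non-trivial representation in $GL_2(\C)$ with finite image. Then $D(X)$ is neither left nor right Noetherian.
\end{corollary}

\begin{proof}
Otherwise Theorem \ref{main} provides a Galois cover $\cO\subseteq\cO'$ of the analytic local ring at $x$, with group $\Gamma$, whose module of vector fields $T'$ is free. By averaging, $T'\cong\cO'\otimes V$ equivariantly, where $V$ is the fibre of $T'$ at the closed point. The hypothesis forces $\Gamma$ to act trivially on $V$. Hence $(T')^\Gamma$, which is the module of vector fields of $\cO$, is free. By \cite{SSt} the point $x$ is smooth, a contradiction.
\end{proof}

\begin{example}
The origin is a cusp of the surface $x^4+y^4+z^4+xyz=0$. Thus Theorem \ref{main2} applies to any affine neighbourhood of the origin containing no other singular point.

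Now let $p,q,r\geq2$ be pairwise coprime and prime to $5$. Let $X$ be a normal affine neighbourhood of the origin in the surface
$$x^p+y^q+z^r+h(x,y,z)=0,$$
where all the monomials of $h$ have degree greater than $1$ for the weights $(1/p,1/q,1/r)$. In general this singularity is neither log canonical nor quasi-homogeneous. Its link is the Brieskorn homology sphere $\Sigma(p,q,r)$, whose fundamental group is a perfect central extension of the triangle group of type $(p,q,r)$.

A non-trivial perfect finite subgroup of $GL_2(\C)$ surjects onto the alternating group $A_5$. Hence a non-trivial representation with finite image would give three generators of $A_5$ with product one and with orders dividing $p$, $q$, $r$. These orders are pairwise coprime and belong to $\{1,2,3\}$. So one of the generators is trivial and the other two are inverse to each other, which is absurd. By Corollary \ref{cor:hyp}, $D(X)$ is not Noetherian for any choice of $h$.
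\end{example}

\begin{thebibliography}{99}

\bibitem{BGG} I.~N. Bernstein, I.~M. Gelfand, S.~I. Gelfand, \emph{Differential operators on a cubic cone}, Russian Math. Surveys 27 (1972).

\bibitem{Cad} C. Cadman, \emph{Using stacks to impose tangency conditions on curves}, Amer. J. Math. 129 (2007).

\bibitem{CS} X. Chen, S. Sun, \emph{Algebraic tangent cones of reflexive sheaves}, Int. Math. Res. Not. (2020).

\bibitem{DPS} J.-P. Demailly, T. Peternell, M. Schneider, \emph{Compact complex manifolds with numerically effective tangent bundles}, J. Algebraic Geom. 3 (1994).

\bibitem{Dru} S. Druel, \emph{The Zariski--Lipman conjecture for log canonical spaces}, Bull. Lond. Math. Soc. 46 (2014).

\bibitem{GK} P. Graf, S.~J. Kov\'acs, \emph{An optimal extension theorem for 1-forms and the Lipman--Zariski conjecture}, Doc. Math. 19 (2014).

\bibitem{Hir} F. Hirzebruch, \emph{Hilbert modular surfaces}, Enseign. Math. 19 (1973).

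\bibitem{Hoc} M. Hochster, \emph{The Zariski--Lipman conjecture in the graded case}, J. Algebra 47 (1977).

\bibitem{Kan} J.-M. Kantor, \emph{Formes et op\'erateurs diff\'erentiels sur les espaces analytiques complexes}, Bull. Soc. Math. France, M\'em. 53 (1977).

\bibitem{KM} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem{KV} A. Kresch, A. Vistoli, \emph{On coverings of Deligne--Mumford stacks and surjectivity of the Brauer map}, Bull. London Math. Soc. 36 (2004).

\bibitem{Lan} S.~G. Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. 101 (1975).

\bibitem{Lev} T. Levasseur, \emph{Op\'erateurs diff\'erentiels sur les surfaces munies d'une bonne $\C^*$-action}, Lecture Notes in Math. 1404, Springer, 1989.

\bibitem{Lip} J. Lipman, \emph{Free derivation modules on algebraic varieties}, Amer. J. Math. 87 (1965).

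\bibitem{Mal} B. Malgrange, \emph{Analytic spaces}, Enseign. Math. 14 (1968).

\bibitem{Muh} J.~L. Muhasky, \emph{The differential operator ring of an affine curve}, Trans. Amer. Math. Soc. 307 (1988).

\bibitem{Ols} M. Olsson, \emph{On proper coverings of Artin stacks}, Adv. Math. 198 (2005).

\bibitem{SSt} G. Scheja, U. Storch, \emph{Differentielle Eigenschaften der Lokalisierungen analytischer Algebren}, Math. Ann. 197 (1972).

\bibitem{SS} S.~P. Smith, J.~T. Stafford, \emph{Differential operators on an affine curve}, Proc. London Math. Soc. 56 (1988).

\bibitem{Vig} J.-P. Vigu\'e, \emph{Op\'erateurs diff\'erentiels sur les c\^ones normaux de dimension 2}, C. R. Acad. Sci. Paris 278 (1974).

\bibitem{Vis} A. Vistoli, \emph{Intersection theory on algebraic stacks and on their moduli spaces}, Invent. Math. 97 (1989).

\bibitem{Wahl} J. Wahl, \emph{Second Chern class and Riemann--Roch for vector bundles on resolutions of surface singularities}, Math. Ann. 295 (1993).

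\end{thebibliography}

\end{document}
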